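\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title[Relaxation of anharmonic chains]{How slowly can an anharmonic chain relax to its steady state?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Oscillator chain, heat bath, hypocoercivity, spectral gap, observability, metastability}
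\subjclass[2020]{82C31, 60H10, 37A25, 93B07}

\begin{document}

\begin{abstract}
We estimate the relaxation time of a chain of $N$ anharmonic oscillators with Langevin heat baths at its ends. The potentials have bounded second and third derivatives, may vary along the chain, and need not be close to quadratic. The relaxation time is at most $N^{CN}$ at equal temperatures and at most $\exp(N^{CN})$ in general. Both bounds are optimal up to a factor $\log N$ in the top exponent. In particular, for any two different temperatures there are uniformly convex chains, with a single anharmonic site, whose relaxation time is doubly exponential in $N$.
\end{abstract}

\maketitle

\section{Introduction}

A chain of oscillators placed between two heat baths is the basic microscopic model of heat conduction in a solid~\cite{BLR,RLL}. The bulk follows Hamilton's equations, while noise and friction act on the two end particles only. Randomness therefore reaches the middle of the chain through a number of Lie brackets proportional to the length $N$, which makes the model a severe test for any theory of convergence to a steady state.

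The known convergence results are of two kinds. Those of the first kind cover strongly nonlinear potentials. Starting with Eckmann, Pillet and Rey-Bellet~\cite{EPR}, existence and uniqueness of the steady state and exponential convergence to it have been proved for large classes of chains and networks~\cite{Car,CEHR,Raq,RT}. These results are qualitative and do not estimate the rate in terms of $N$. Some restriction on the potentials is needed, since a pinning that grows much faster than the interaction can destroy the spectral gap~\cite{HM1}. Results of the second kind give explicit rates, but stay close to the linear case. For harmonic chains, Becker and Menegaki~\cite{BM} showed that the gap is of order $N^{-3}$ in the homogeneous case and can be exponentially small in the presence of an impurity or of disorder. Menegaki~\cite{Men} obtained the rate $N^{-3}$ for anharmonic perturbations of the homogeneous chain that vanish like a power of $N$.

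The problem of finding quantitative rates for anharmonic chains was raised by Villani~\cite[Section 9.2]{Vil}. To our knowledge it has remained open outside the perturbative regime. One obstacle is that the linearized dynamics has time-dependent coefficients, which oscillate arbitrarily fast at high energy. Another is that the steady state is not explicit when the temperatures differ.

Here we solve the problem for potentials with bounded second and third derivatives. Let $\tau^*(N)$ be the worst relaxation time in this class, as defined below. For large $N$ we prove
\begin{equation}\label{EQ: MAIN}
\begin{aligned}
 cN&\le \log \tau^*(N)\le CN\log N &&\text{at equal temperatures},\\
 cN&\le \log\log \tau^*(N)\le CN\log N &&\text{at different temperatures}.
\end{aligned}
\end{equation}
The first lower bound is the impurity effect of~\cite{BM}. The other three bounds are our contribution. Unlike those of~\cite{Men}, the upper bounds require no smallness. They come from an inequality, proved in Section~\ref{SEC: OBS}, that recovers the state of a linear system from the trajectory of one coordinate, with no regularity of the coefficients in time. It is applied to the chain in Section~\ref{SEC: UPPER}. In Section~\ref{SEC: LOWER} we show that the second exponential is real: a chain can work as a heat engine that keeps one localized mode at an exponentially large energy.

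We now specify the model. For $N\ge2$ and $x=(q,p)\in\bbR^{2N}$ let
\[
 H(x)=\frac12|p|^2+\Phi(q),\qquad \Phi(q)=\sum_{j=1}^NU_j(q_j)+\sum_{j=1}^{N-1}V_j(q_{j+1}-q_j).
\]
With $\Theta=e_1e_1^T+e_Ne_N^T$ and temperatures $T_L,T_R>0$, the dynamics is
\begin{equation}\label{EQ: MODEL}
 dq=p\,dt,\qquad dp=-(\nabla\Phi(q)+\Theta p)\,dt+\sqrt{2T_L}\,e_1dB^1+\sqrt{2T_R}\,e_NdB^2 ,
\end{equation}
where $B$ is a standard planar Brownian motion. We abbreviate this to $dX=b(X)dt+\sigma dB$, and write $P_t$ for the semigroup and $L$ for the generator.

\begin{definition}
Let $\Lambda\ge1$. The chain is \emph{$\Lambda$-admissible} if its potentials are smooth, vanish at $0$, and satisfy for all $j$
\begin{gather*}
 |U_j'(0)|,\ |V_j'(0)|,\ |U_j''|,\ |U_j'''|,\ |V_j'''|\le\Lambda,\\
 \Lambda^{-1}\le V_j''\le\Lambda,\qquad U_j''(s)\ge\Lambda^{-1}\ \text{ for }|s|\ge\Lambda .
\end{gather*}
Its \emph{relaxation time} is the infimum of all $\tau>0$ such that, for an invariant probability measure $\mu$,
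\begin{equation}\label{EQ: TAU}
 \|P_t(x,\cdot)-\mu\|_{\TV}\le 3(1+|x|^2)e^{-t/\tau}\qquad\text{for all }x\in\bbR^{2N},\ t\ge0 .
\end{equation}
The total variation distance is normalized to take values in $[0,1]$. We denote by $\tau^*(N)$ the supremum of the relaxation times of $\Lambda$-admissible chains of length $N$.
\end{definition}

\begin{remark}
Pinning potentials with several wells are allowed. The upper bounds in~\eqref{EQ: MAIN} hold for every $\Lambda$, and the lower bounds for $\Lambda\ge\Lambda_0(T_L,T_R)$.
\end{remark}

\section{Observability from a single coordinate}\label{SEC: OBS}

In the linearized chain, each unknown can be found from the derivative of the preceding one. Repeated differentiation is not available, however, because the coefficients have no uniform regularity in time. We instead count sign changes by a robust form of Rolle's theorem, and use this count to bound logarithmic derivatives in the mean. The idea of multiplying bounds for successive logarithmic derivatives comes from Nazarov's proof of the Tur\'an lemma~\cite{Naz}.

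\begin{theorem}\label{THM: OBS}
Let $\Lambda\ge1$, and let $A(t)$, $t\in[0,1]$, be a measurable family of real $n\times n$ matrices with $\|A(t)\|\le\Lambda$ and $A_{jk}=0$ for $k>j+1$. Suppose that each $A_{j,j+1}$ has constant sign and modulus at least $\Lambda^{-1}$. Then every real solution of $y'=A(t)y$ satisfies
\[
 \max_{[0,1]}|y|\le e^{2\Lambda+6}(6\Lambda n)^{4n}\,\|y_1\|_{L^2(0,1)} .
\]
\end{theorem}

\begin{proof}
After changing the signs of some components, $a_k:=A_{k,k+1}\in[\Lambda^{-1},\Lambda]$. Put $a_n=1$ and $y_{n+1}=0$. Normalize $\max|y|=1$, so that $|y|\ge e^{-\Lambda}$ on $[0,1]$. Take any $\eps\in(0,1]$ with $\eps\ge\|y_1\|_{L^2}$, and set
\[
 R_0=\eps,\qquad R_k=(\eps^2+y_1^2+\dots+y_k^2)^{1/2},\qquad \ell=\log(12/\eps).
\]
The structure of $A$ gives, almost everywhere and for $1\le k\le n$,
\begin{equation}\label{EQ: BASIC}
 |R_{k-1}'|\le\Lambda R_k,\qquad |y_k'-a_ky_{k+1}|\le\Lambda R_k .
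\end{equation}

We first count sign changes. The sets $E_k^\pm=\{t:\pm y_k(t)\ge R_{k-1}(t)\}$ are compact and disjoint. Let $m_k$ be the largest length of an increasing sequence of times that lie alternately in the two sets. Then $m_k$ is finite and $m_{n+1}=0$. By~\eqref{EQ: BASIC}, the angle $\theta_k=\arctan(y_k/R_{k-1})$ satisfies
\[
 \Big|\theta_k'-a_k\frac{R_{k-1}y_{k+1}}{R_k^2}\Big|\le2\Lambda .
\]
Let $t<t'$ with $t\in E_k^+$ and $t'\in E_k^-$. If $(t,t')$ does not meet $E_{k+1}^-$, then $\theta_k'\ge-3\Lambda$ there. Since $\theta_k$ drops by at least $\pi/2$, we get $t'-t\ge1/(2\Lambda)$. The same holds with the signs reversed. Thus all but at most $2\Lambda$ of the $m_k-1$ gaps of a longest alternating sequence contain a point of $E_{k+1}^\pm$, with the sign of the right endpoint of the gap. Deleting one term from a sequence of signs shortens its longest alternating subsequence by at most two. Hence $m_{k+1}\ge m_k-1-4\Lambda$, and so $m_k\le5\Lambda n$ for all $k$.

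Now fix $k<n$. Cutting $[0,1]$ at the successive first visits to the opposite set, for the indices $k$ and $k+1$, we obtain at most $10\Lambda n$ intervals $J$ on each of which
\[
 s\,y_k\ge-R_{k-1},\qquad s'y_{k+1}\ge-R_k
\]
for some fixed signs $s,s'$. On $J$ we have $R_k+sy_k\ge R_k/4$. So $g=\log(R_k+sy_k)$ lies between $\log(\eps/4)$ and $\log3$, and its oscillation is at most $\ell$. Moreover,
\[
 g'=\frac{s\,y_k'}{R_k}+\frac{R_{k-1}R_{k-1}'}{R_k(R_k+sy_k)},
 \qquad\text{hence}\qquad \Big|g'-s\,a_k\frac{y_{k+1}}{R_k}\Big|\le5\Lambda .
\]
Since $|y_{k+1}|\le s'y_{k+1}+2R_k$ on $J$, it follows that $\int_Ja_k|y_{k+1}|/R_k\le\ell+7\Lambda|J|$. Summing over $J$ gives
\[
 \int_0^1\frac{R_{k+1}}{R_k}\,dt\le1+10\Lambda^2n\ell+7\Lambda^2\le14\Lambda^2n\ell .
\]

By Jensen's inequality and summation over $k$,
\[
 \int_0^1\log R_n\,dt-\int_0^1\log R_1\,dt\le n\log(14\Lambda^2n\ell).
\]
The first integral is at least $-\Lambda$. The second is at most $\log(\sqrt2\,\eps)\le3-\ell$, again by Jensen's inequality. Using $\log\ell\le\ell/(2n)+\log(2n)$, we conclude that $\ell\le2\Lambda+6+2n\log(28\Lambda^2n^2)$. As this holds for every $\eps$ allowed above, the theorem follows.
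\end{proof}

\begin{remark}
The order $n\log n$ of the exponent is optimal, as the system $y_k'=y_{k+1}$ with $y_1=t^{n-1}/(n-1)!$ shows.
\end{remark}

\section{Upper bounds for the relaxation time}\label{SEC: UPPER}

Theorem~\ref{THM: OBS} is used twice in this section. For the adjoint linearized equation it shows that the noise spreads to every direction. For the linearized equation itself it shows that the baths remove a definite fraction of the energy.

\subsection{Preliminaries}
The chain is $\Lambda$-admissible. Positive constants $c,C$ depend only on $\Lambda,T_L,T_R$. The letter $K$ denotes a quantity of the form $N^{CN}$, and may change from line to line. Admissibility gives $\|\nabla b\|+\|\nabla^2b\|\le C$ and $q\cdot\nabla\Phi\ge c|q|^2-CN$. Therefore $\cV=H+C_1N$, with a suitable constant $C_1$, satisfies
\begin{equation}\label{EQ: COERCIVE}
 c(|x|^2+N)\le\cV(x)\le C(|x|^2+N),\qquad \cV(x)\le C(|b(x)|^2+N).
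\end{equation}

We use two classical facts. The first is the duality formula of the Malliavin calculus~\cite[Section 1.3]{Nua}: if $F\in\mathbb D^{1,2}$ and $u$ is bounded and adapted, then
\begin{equation}\label{EQ: DUAL}
 \bbE\int_0^1D_sF\cdot u_s\,ds=\bbE\Big[F\int_0^1u_s\cdot dB_s\Big].
\end{equation}
For the second, let $C_P(\mu)\in(0,\infty]$ be the best constant in the Poincar\'e inequality $\Var_\mu f\le C_P\int|\nabla f|^2d\mu$. If $\mu$ has density proportional to $e^{-\phi-\psi}$ with $\nabla^2\phi\ge\lambda>0$ and $|\psi|\le M$, then $C_P(\mu)\le e^{4M}/\lambda$; see~\cite[Chapter 4]{BGL}.

\subsection{Smoothing and dissipation}

\begin{lemma}\label{LEM: SMOOTH}
For $f\in C_b^1(\bbR^{2N})$,
\begin{equation}\label{EQ: REVERSE}
 |\nabla P_1f|^2\le K\big(P_1f^2-(P_1f)^2\big).
\end{equation}
For Borel $f$ with $0\le f\le1$ and all $x,x'$,
\begin{equation}\label{EQ: HARNACK}
 \sqrt{\log(2/P_1f(x'))}\le\sqrt{\log(2/P_1f(x))}+K|x-x'| .
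\end{equation}
\end{lemma}

\begin{proof}
Let $J_t=\partial X_t/\partial x$, $u_s=J_s^{-1}\sigma$ and $\cC=\int_0^1u_su_s^Tds$. For a vector $\xi$, the function $(v,w)=(J_s^{-1})^T\xi$ solves
\[
 v'=\nabla^2\Phi(q_s)w,\qquad w'=-v+\Theta w .
\]
In the order $(w_1,v_1,w_2,v_2,\dots)$ this system has the form required in Theorem~\ref{THM: OBS}, with superdiagonal entries $-1$ and $-V_j''$. Thus $\xi^T\cC\xi\ge2T_L\int_0^1w_1^2\ge|\xi|^2/K$ for every noise path.

The bounds on $\nabla b$ and $\nabla^2b$ and Gronwall's lemma give $\|J_t^{\pm1}\|\le C$ and $\|D_sJ_t^{\pm1}\|\le C$ for $s,t\le1$. So for $|\xi|=1$ the vector $Z=\cC^{-1}\xi$ belongs to $\mathbb D^{1,2}$, with $|Z|+|D_sZ|\le K$. Since $D_sX_1=J_1u_s$,
\[
 \nabla f(X_1)\cdot J_1\xi=\sum_iZ_i\int_0^1D_s[f(X_1)]\cdot u_s^i\,ds ,
\]
where $u^i$ is the $i$-th row of $u$. Apply~\eqref{EQ: DUAL} to $F=f(X_1)Z_i$. With $Y=\int_0^1u_sdB_s$, this yields
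\begin{equation}\label{EQ: GRAD}
 |\nabla P_1f(x)|\le K\,\bbE\big[|f(X_1)|(1+|Y|)\big].
\end{equation}
Each component of $Y$ is the value of a continuous martingale with quadratic variation at most $C$. Hence $\bbE e^{cY_i^2}\le2$, and by convexity $\bbE e^{c|Y|^2/(2N)}\le2$.

Subtracting the constant $P_1f(x)$ from $f$ in~\eqref{EQ: GRAD} and using the Cauchy--Schwarz inequality gives~\eqref{EQ: REVERSE}. Next let $0<f\le1$ and $P=P_1f(x)$. Jensen's inequality for the probability density $f(X_1)/P$ gives $\bbE[f(X_1)|Y|]\le CP\sqrt{N\log(2/P)}$. By~\eqref{EQ: GRAD}, the function $\sqrt{\log(2/P_1f)}$ is $K$-Lipschitz. Approximation in $L^1(P_1(x,\cdot)+P_1(x',\cdot))$ extends this to~\eqref{EQ: HARNACK}.
\end{proof}

\begin{lemma}\label{LEM: LYAP}
There are an integer $k_0\le K$ and a number $B_0\le K$ such that $\cV(x)\le B_0(1+|x|^2)$ and
\[
 P_k\cV\le\tfrac14\cV+B_0\qquad\text{for all integers }k\ge k_0 .
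\]
There is an invariant probability measure $\mu$ with $\mu(\cV)\le4B_0/3$.
\end{lemma}

\begin{proof}
Let $\bar X=(\bar q,\bar p)$ solve $\bar X'=b(\bar X)$ with $\bar X_0=x$. The velocity $\bar X'=(\bar p,\bar p')$ solves the linearized equation. In the order $(\bar p_1,\bar p_1',\bar p_2,\bar p_2',\dots)$, Theorem~\ref{THM: OBS} applies and gives $\int_0^1\bar p_1^2\ge|b(x)|^2/K$. Also $\bbE|X_t-\bar X_t|^2\le C$ for $t\le1$, by Gronwall's lemma. Since $LH=T_L+T_R-p_1^2-p_N^2$, we get from~\eqref{EQ: COERCIVE}
\[
 P_1\cV\le\cV+C-\frac12\int_0^1\bar p_1^2\,dt\le(1-K^{-1})\cV+CN .
\]
Iteration proves the first assertion. It also gives $\sup_tP_t\cV(0)<\infty$, so the Krylov--Bogolyubov construction yields an invariant $\mu$ with $\mu(\cV)<\infty$. Then $\mu(\cV)\le\frac14\mu(\cV)+B_0$.
\end{proof}

The set $\cS=\{\cV\le8B_0\}$ has diameter at most $K$, and $\mu(\cS)\ge1/2$. The next lemma is Harris' theorem in the form given by Hairer and Mattingly~\cite{HM2}. We repeat their argument to keep track of the constants.

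\begin{lemma}\label{LEM: HARRIS}
Suppose that $\|P_k(x,\cdot)-P_k(x',\cdot)\|_{\TV}\le1-\alpha$ for all $x,x'\in\cS$, where $k\ge k_0$ is an integer and $\alpha\in(0,1)$. Then $\tau\le3k/\alpha$.
\end{lemma}

\begin{proof}
Let $\beta=\alpha/(4B_0)$ and $S=\cV(x)+\cV(x')$, and put $d(x,x')=1_{x\ne x'}(1+\beta S)$. Couple $P_k(x,\cdot)$ and $P_k(x',\cdot)$ maximally. By Lemma~\ref{LEM: LYAP}, the expected value of $d$ is at most $1-\alpha/2+\beta S/4$ if $S\le8B_0$, and at most $1+\beta S/2$ otherwise. In both cases it is at most $(1-\alpha/3)d(x,x')$. Iterating and integrating over $x'$ with respect to $\mu$ gives
\[
 \|P_{jk}(x,\cdot)-\mu\|_{\TV}\le2(1+|x|^2)e^{-\alpha j/3}.
\]
The distance to $\mu$ is nonincreasing in time and $2e^{1/3}<3$, so~\eqref{EQ: TAU} follows.
\end{proof}

\subsection{Relaxation rates}

\begin{theorem}\label{THM: UPPER}
There is $C=C(\Lambda,T_L,T_R)$ with the following property. Every $\Lambda$-admissible chain has a unique invariant probability measure $\mu$, and
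\begin{equation}\label{EQ: UPPER}
 \tau\le\exp(N^{CN}),\qquad \tau\le N^{CN}\big(1+C_P(\mu)\big).
\end{equation}
If $T_L=T_R$, then $\tau\le N^{CN}$, and for all $f\in L^2(\mu)$
\begin{equation}\label{EQ: GAP}
 \|P_tf-\mu(f)\|_{L^2(\mu)}\le2\exp(-N^{-CN}t)\,\|f-\mu(f)\|_{L^2(\mu)} .
\end{equation}
\end{theorem}

\begin{proof}
Let $x,x'\in\cS$ and $0\le f\le1$. If $P_1f(x)\ge1/2$, then $P_1f(x')\ge e^{-K}$ by~\eqref{EQ: HARNACK}. In any case, therefore, $P_1f(x)-P_1f(x')\le1-e^{-K}$. Lemma~\ref{LEM: HARRIS} with $k=k_0$ and $\alpha=e^{-K}$ gives the first bound in~\eqref{EQ: UPPER}, and with it the uniqueness of $\mu$.

Suppose that $C_P=C_P(\mu)$ is finite. Integrating~\eqref{EQ: REVERSE} against $\mu$ gives $\Var_\mu P_1f\le C_PK(\Var_\mu f-\Var_\mu P_1f)$. Hence, by density, for all $f\in L^2(\mu)$
\begin{equation}\label{EQ: VAR}
 \Var_\mu P_kf\le e^{-2\ell}\Var_\mu f,\qquad \ell=\frac{k}{2(1+C_PK)} .
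\end{equation}
Let $0\le f\le1$ and $g=|P_kf-\mu(f)|$. Then $\mu(P_1g)=\mu(g)\le e^{-\ell}$, so $P_1g\le2e^{-\ell}$ at some point of $\cS$. By~\eqref{EQ: HARNACK}, $\sqrt{\log(2/P_1g)}\ge\sqrt\ell-K$ on all of $\cS$. Thus there is $k$ with $k_0\le k\le K(1+C_P)$, independent of $f$, for which
\[
 |P_{k+1}f-\mu(f)|\le P_1g\le\tfrac14\qquad\text{on }\cS .
\]
Lemma~\ref{LEM: HARRIS} with $\alpha=1/2$ gives the second bound in~\eqref{EQ: UPPER}.

If $T_L=T_R=T$, then $\mu$ has density proportional to $e^{-H/T}$. Choose a smooth compactly supported $\phi$, depending only on $\Lambda$, with $\phi''\ge2\Lambda$ on $[-\Lambda,\Lambda]$ and $\phi''\ge-1/(2\Lambda)$ everywhere. Then $H+\sum_j\phi(q_j)$ has Hessian at least $1/(2\Lambda)$ and differs from $H$ by at most $CN$. So $C_P(\mu)\le e^{CN}$, and the remaining claims follow from~\eqref{EQ: UPPER} and~\eqref{EQ: VAR}.
\end{proof}

\section{Doubly exponential relaxation out of equilibrium}\label{SEC: LOWER}

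We now construct a chain with two very long-lived states. It is a classical version of the three-level maser of Scovil and Schulz-DuBois~\cite{SS}. Three modes are localized at the centre. One is heated by the hot bath, one is cooled by the cold bath, and one is almost isolated. A weak resonant nonlinearity diverts part of the heat flow into the isolated mode. The gain is cubic in the energy of that mode, while the loss is linear. Hence there is a threshold, which we place at an exponentially large energy.

By reflection we may assume $T_L\ge T_R$. Fix an integer $h\ge20$. If $T_L>T_R$, take it so large that
\begin{equation}\label{EQ: INVERSION}
 \frac{T_L}{h+3}>\frac{T_R}{h}.
\end{equation}
Next a coupling constant $\kappa>0$ is chosen small, and finally $N$ is taken large. The constants in $O(\kappa)$, $O(\kappa^2)$, $O(1+\kappa n)$ and the constants $C_0$ are independent of $\kappa$ and $N$. All other constants may depend on $\kappa$, but not on $N$.

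\subsection{A harmonic chain with three localized modes}
Let $n=\lfloor(N-3)/2\rfloor$, $m=n+2$ and $\eta=\kappa^n$. Put
\[
 (j_0,j_1,j_2)=(m,m+1,m-1),\qquad \Omega_0\in[0.9,1.1],\quad\Omega_1=h,\quad\Omega_2=h+3 .
\]
Let $G$ be the symmetric tridiagonal matrix with off-diagonal entries $-\kappa$ and
\[
 G_{j_aj_a}=\Omega_a^2,\qquad G_{jj}=\Omega_2^2+1\ \ (j\le n),\qquad G_{jj}=\Omega_1^2-1\ \ (j\ge n+4).
\]
The potential $\frac12q^TGq$ is that of a chain with $V_j''=\kappa$ and $\frac12\le U_j''\le(h+4)^2$. Its drift is $Ax=(p,-Gq-\Theta p)$. The eigenvalues of $A$ are the zeros of $\det Q(\lambda)$, where $Q(\lambda)=\lambda^2+\lambda\Theta+G$.

\begin{lemma}\label{LEM: MODES}
The matrix $A$ has simple eigenvalues $\lambda_a=-\gamma_a+i\omega_a=i\Omega_a+O(\kappa^2)$, $a=0,1,2$, and for a suitable $\Omega_0=1+O(\kappa^2)$ we have $\omega_2-\omega_1=3\omega_0$. The null vector $v_a$ of $Q(\lambda_a)$ with $v_a(j_a)=1$ satisfies
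\begin{equation}\label{EQ: VECTOR}
 v_a=e_{j_a}+O(\kappa),\qquad v_a(j)=\frac{\kappa(1+O(\kappa))}{G_{jj}-\Omega_a^2}\quad\text{for }|j-j_a|=1 .
\end{equation}
Furthermore,
\begin{equation}\label{EQ: RATES}
\begin{gathered}
 2^{-n}\eta^2\le\gamma_1,\ \gamma_2,\ |v_1(N)|^2,\ |v_2(1)|^2\le2^n\eta^2,\\
 \gamma_0,\ |v_1(1)|^2,\ |v_2(N)|^2\le100^{-2n}\eta^2,\qquad \gamma_0\ge e^{-C_0n}\eta^2 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $d_j(\lambda)$ be the diagonal entries of $Q(\lambda)$. Its off-diagonal part has norm at most $2\kappa$. In the disc $\Delta_a=\{|\lambda-i\Omega_a|\le1/(10h)\}$ we have $|d_j|\ge1/2$ for $j\ne j_a$. The minor obtained by deleting row and column $j_a$ is therefore invertible by a Neumann series, and the Schur complement is $\lambda^2+\Omega_a^2+O(\kappa^2)$. Rouch\'e's theorem gives exactly one eigenvalue in $\Delta_a$, which is simple, and the Neumann series gives~\eqref{EQ: VECTOR}. The quantity $\omega_2-\omega_1-3\omega_0=3-3\Omega_0+O(\kappa^2)$ is continuous in $\Omega_0$, so it vanishes for some $\Omega_0$.

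The imaginary part of $v_a^*Q(\lambda_a)v_a=0$ gives
\begin{equation}\label{EQ: DAMP}
 2\gamma_a|v_a|^2=|v_a(1)|^2+|v_a(N)|^2 .
\end{equation}
For $j\le n$ we have $\kappa v_a(j+1)=d_jv_a(j)-\kappa v_a(j-1)$, where $v_a(0)=0$. By induction $|v_a(j)|$ increases in this range, and $\kappa|v_a(j+1)/v_a(j)|$ is within $\kappa$ of $|d_j|$. For $a=2$ we have $d_j=1+O(\kappa^2)$ when $2\le j\le n$, so $|v_2(1)|=\eta\,e^{O(1+\kappa n)}$. For $a=0,1$ we have $121\le|d_j|\le(h+5)^2$. The right block, which has $n$ or $n+1$ sites, is treated in the same way with the modes $1$ and $2$ exchanged. Together with~\eqref{EQ: VECTOR} and~\eqref{EQ: DAMP}, this gives~\eqref{EQ: RATES}.
\end{proof}

Let $\nu_a=v_a^T(2\lambda_a+\Theta)v_a=2i\Omega_a+O(\kappa)$. The spectral projection of $A$ for $\lambda_a$ is
\[
 \Pi_ax=\nu_a^{-1}\,v_a^T\big(p+(\lambda_a+\Theta)q\big)\,(v_a,\lambda_av_a).
\]
Put $\Pi=\mathrm{Id}-\sum_a(\Pi_a+\bar\Pi_a)$. All these projections are bounded uniformly in $N$. The point of the next lemma is that its exponent does not depend on $\kappa$. For small $\kappa$, all the remaining modes are thus much more strongly damped than the three localized ones.

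\begin{lemma}\label{LEM: FAST}
We have $\|e^{tA}\Pi\|\le C\exp(-e^{-8n}t)$ for $t\ge0$. The Gaussian vector $Z_t=\int_0^te^{(t-s)A}\sigma\,dB_s$ has covariance at most $C\,\mathrm{Id}$.
\end{lemma}

\begin{proof}
Let $Q(i\omega)u=f$, with $\omega$ real and $i\omega$ outside the discs $\Delta_a$ and their conjugates. If $\omega^2$ is not within $4\kappa$ of $\Omega_2^2+1$ or $\Omega_1^2-1$, then all $|d_j|\ge4\kappa$ and $|u|\le|f|/(2\kappa)$. Suppose that $|\omega^2-\Omega_2^2-1|\le4\kappa$. The first $n$ equations give $|u_2|\le C(|u_1|+|f|)$ and
\[
 |u_{j+1}|\le4|u_j|+|u_{j-1}|+|f|/\kappa,\qquad 2\le j\le n .
\]
In the other equations $|d_j|\ge1/2$. Hence $|u|\le C7^n(|u_1|+|f|)$. The imaginary part of $u^*Qu$ gives $|\omega||u_1|^2\le|f||u|$, and so $|u|\le C49^n|f|$. The remaining case is symmetric.

It follows that $\|(i\omega-A)^{-1}\Pi\|\le C49^n$ for such $\omega$; for $|\omega|\ge2\|A\|$ this is immediate. Inside the discs, $(\lambda-A)^{-1}\Pi$ is holomorphic, and on their boundaries it is bounded by $C$. So the estimate holds for all real $\omega$. For $x$ in the range of $\Pi$, the resolvent identity and Plancherel's theorem now give
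\[
 \int_0^\infty|e^{tA}x|^2dt\le C49^{2n}\int_0^\infty e^{-2t}|e^{tA}x|^2dt\le C49^{2n}|x|^2 .
\]
The energy $|p|^2+q^TGq$ is comparable to $|x|^2$ and does not increase along $e^{tA}$. It is therefore halved within a time $C49^{2n}$. As $49^2<e^8$, the first claim follows.

The covariance of $Z_t$ increases with $T_R$. When $T_R=T_L$ it is bounded by the Gibbs covariance $T_L\diag(G^{-1},\mathrm{Id})$, which proves the second claim.
\end{proof}

\subsection{The anharmonic site and averaging}
Let $\zeta_a$ be the $q_m$-component of $\Pi_ax$, and let $y=\Pi x$. Then $(\zeta_0,\zeta_1,\zeta_2,y)$ are linear coordinates on phase space, and
\[
 q_m=\sum_a(\zeta_a+\bar\zeta_a)+Y,
\]
where $Y$ is the $q_m$-component of $y$. If $\eps W$ is added to $U_m$, then~\eqref{EQ: MODEL} gives
\begin{equation}\label{EQ: ZETA}
 d\zeta_a=\big(\lambda_a\zeta_a+i\eps\beta_aW'(q_m)\big)dt+d\xi_a,\qquad \beta_a=i\,v_a(m)^2/\nu_a .
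\end{equation}
Here $\xi_a$ is a linear function of $B$. Write $d\langle\xi_a,\bar\xi_a\rangle=2\gamma_as_a\,dt$. By~\eqref{EQ: VECTOR} and~\eqref{EQ: DAMP}, we have $c\le|\beta_a|\le C$, $\beta_a=|\beta_a|(1+O(\kappa))$ and
\[
 s_a=|\beta_a|\frac{T_a}{\Omega_a}(1+O(\kappa)),\qquad T_a:=\frac{T_L|v_a(1)|^2+T_R|v_a(N)|^2}{|v_a(1)|^2+|v_a(N)|^2}.
\]
By~\eqref{EQ: RATES}, $T_2\to T_L$ and $T_1\to T_R$ as $N\to\infty$.

Assume now that $T_L>T_R$. Put $g_1=\re(\beta_0\beta_2)$ and $g_2=\re(\beta_0\bar\beta_1)$. Condition~\eqref{EQ: INVERSION} implies
\begin{equation}\label{EQ: GAIN}
 g:=g_2s_2-g_1s_1\ge c>0 .
\end{equation}
This is the only place where the temperature difference is used. Define
\[
 \Gamma=3\gamma_0+\gamma_1+\gamma_2,\qquad \rho=e^{n/40},\qquad I_*=\rho^8,\qquad \eps=\Big(\frac{\gamma_0\Gamma}{48\,g\,I_*^2}\Big)^{1/2}.
\]
From~\eqref{EQ: RATES},
\begin{equation}\label{EQ: SEPARATE}
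 \eps+\gamma_0\le30^{-n}\min(\gamma_1,\gamma_2)\le\eta^2,\qquad 30^{-n}I_*^{10}\le1 .
\end{equation}
We take $W(s)=\frac15s^5\phi(s/\sqrt{I_*})$, where $\phi$ is a fixed smooth compactly supported function equal to $1$ on $[-5,5]$. Then $|W'|\le CI_*^2$, and $\eps W''$ and $\eps W'''$ tend to zero uniformly as $N\to\infty$. The resulting chain has uniformly convex potentials and is $\Lambda$-admissible with $\Lambda$ independent of $N$.

Write $I=|\zeta_0|^2$, and $J_a=|\zeta_a|^2$ for $a=1,2$. Let
\[
 \cU=\{|\zeta_1|,|\zeta_2|,|y|\le\rho\},\qquad \cD=\cU\cap\{I\le4I_*\}.
\]
On $\cD$ we have $W'(q_m)=q_m^4$. We shall compare $L$ on $\cD$ with
\[
 \bar L=\sum_a\gamma_a\big(2s_a\partial_a\bar\partial_a-\zeta_a\partial_a-\bar\zeta_a\bar\partial_a\big)
 +i\eps\sum_a\big(\beta_a\cN_a\partial_a-\bar\beta_a\bar\cN_a\bar\partial_a\big),
\]
where $\partial_a=\partial/\partial\zeta_a$ and
\[
 \cN_0=12\bar\zeta_0^2\bar\zeta_1\zeta_2,\qquad \cN_1=4\bar\zeta_0^3\zeta_2,\qquad \cN_2=4\zeta_0^3\zeta_1 .
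\]
The comparison uses perturbed test functions, as in~\cite{PSV}. Let $\cR=\sum_ai\omega_a(\zeta_a\partial_a-\bar\zeta_a\bar\partial_a)$. A monomial in $\zeta,\bar\zeta$ has \emph{frequency} $\theta$ if it is an eigenfunction of $\cR$ with eigenvalue $i\theta$.

\begin{lemma}\label{LEM: AVERAGE}
Let $F(\zeta,\bar\zeta)$ be a real polynomial of degree at most $8$, with coefficients bounded by $1$ and $\cR F=0$. There is a real polynomial $\chi(\zeta,\bar\zeta,y)$ such that
\[
 |\chi|+|\nabla\chi|\le\sqrt{\gamma_0},\qquad |L(F+\chi)-\bar LF|\le\gamma_0\qquad\text{on }\cD .
\]
\end{lemma}

\begin{proof}
We may replace $W'(q_m)$ by $q_m^4$ in $L$. Use orthonormal coordinates for $y$. Say that a polynomial of bounded degree is $O^*(\eta^k)$ if its coefficients are at most $\eta^ke^{C_0n}$ for large $N$. Powers of $N$ and constants depending on $\kappa$ are absorbed by this notation.

Write $L=\cR+L_y+L_1$, where $L_y$ generates $dy=Ay\,dt+\Pi\sigma\,dB$. The operator $L_1$ consists of the terms with a factor $\gamma_a$ or $\eps$ and of the second order terms with at least one derivative in $\zeta,\bar\zeta$. Its coefficients are $O^*(\eta^2)$, except for those of the mixed second derivatives, which are $O^*(\eta)$. Since $F$ does not depend on $y$, we get $LF=L_1F=O^*(\eta^2)$.

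Expand $LF$ into terms $\mathsf m(\zeta,\bar\zeta)P(y)$, where $\mathsf m$ is a monomial. Its frequency is $\theta=k\cdot\omega$ with $k\in\mathbb Z^3$ and $\sum|k_a|\le5$. Since $\omega=(1,h,h+3)+O(\kappa^2)$ and $h\ge20$, we have $|\theta|\ge1/2$ unless $k=0$ or $k=\pm(3,1,-1)$, in which cases $\theta=0$. Let $\langle P\rangle$ denote the mean of $P$ under the centered Gaussian measure that is stationary for $L_y$. We claim that
\begin{equation}\label{EQ: RESONANT}
 \sum_{\theta=0}\mathsf m\,\langle P\rangle=\bar LF .
\end{equation}
Indeed, among the second order terms only $\partial_a\bar\partial_a$ preserves frequencies. In $q_m^4\partial_aF$, the odd powers of $Y$ have mean zero. For the even powers $\sum|k_a|$ is odd, so $\theta=0$ requires $k=\pm(3,1,-1)$. This excludes $Y^2$ and $Y^4$, and selects from $q_m^4$ exactly the term $\cN_a$.

Now define
\[
 \chi=\sum\mathsf m\int_0^\infty e^{i\theta t}\big(e^{tL_y}P-\langle P\rangle\big)dt-\sum_{\theta\ne0}\mathsf m\,\frac{\langle P\rangle}{i\theta}.
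\]
If $y'$ is an independent stationary vector, then
\[
 e^{tL_y}P(y)-\langle P\rangle=\bbE\big[P(e^{tA}y+\Pi Z_t)-P(e^{tA}y'+\Pi Z_t)\big].
\]
By Lemma~\ref{LEM: FAST}, the integrals converge and $\chi=O^*(\eta^2)$. By~\eqref{EQ: RESONANT}, $(\cR+L_y)\chi=\bar LF-LF$. Hence
\[
 L(F+\chi)-\bar LF=L_1\chi=O^*(\eta^3).
\]
All coordinates are at most $e^n$ on $\cD$. Since $\gamma_0\ge e^{-C_0n}\eta^2$ and $C_0$ does not depend on $\kappa$, the lemma follows when $\kappa$ is small.
\end{proof}

We can now exhibit the competition between gain and loss.

\begin{lemma}\label{LEM: DRIFT}
There is a real polynomial $\Psi$ such that, on $\cD$, we have $|\Psi-I|\le1$ and
\[
 L\Psi=2\gamma_0I\Big(\frac{I^2}{I_*^2}-1\Big)+O(\gamma_0\rho^4),\qquad |\sigma^T\nabla\Psi|^2\le C\gamma_0I_*\rho^2 .
\]
\end{lemma}

\begin{proof}
The monomial $M=\bar\zeta_0^3\bar\zeta_1\zeta_2$ has frequency zero. Direct computation gives
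\begin{align*}
 \bar LI&=2\gamma_0(s_0-I)+24\eps\re(i\beta_0M),\\
 \bar LM&=-\Gamma M+4i\eps I^3(\beta_2J_1-\bar\beta_1J_2)-36i\eps\bar\beta_0I^2J_1J_2,\\
 \bar L(I^3J_a)&=2\gamma_aI^3(s_a-J_a)+O\big((\gamma_0+\eps)I_*^6\big)\qquad\text{on }\cD .
\end{align*}
Put
\[
 F=I+\frac{24\eps}{\Gamma}\re(i\beta_0M)+\frac{96\eps^2}{\Gamma}I^3\Big(\frac{g_2J_2}{2\gamma_2}-\frac{g_1J_1}{2\gamma_1}\Big).
\]
In $\bar LF$ the displayed terms in $M$, $I^3J_1$ and $I^3J_2$ cancel. Using~\eqref{EQ: SEPARATE}, we obtain on $\cD$
\[
 \bar LF=2\gamma_0(s_0-I)+\frac{96\eps^2}{\Gamma}\big(gI^3+O(I_*^2\rho^4)\big).
\]
By the choice of $\eps$, $96g\eps^2/\Gamma=2\gamma_0/I_*^2$. So $\Psi=F+\chi$, with $\chi$ from Lemma~\ref{LEM: AVERAGE}, has the stated drift. The bound $|\Psi-I|\le1$ follows from~\eqref{EQ: SEPARATE}.

Finally, $|\sigma^T\nabla\zeta_a|\le C\sqrt{\gamma_a}$. The three terms of $F$ therefore contribute to $|\sigma^T\nabla F|$ at most $C$ times
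\[
 \sqrt{\gamma_0I_*},\qquad \eps\,\Gamma^{-1/2}I_*^{3/2}\rho,\qquad \gamma_0I_*\rho\,\min(\gamma_1,\gamma_2)^{-1/2}.
\]
Each of these is $O(\rho\sqrt{\gamma_0I_*})$.
\end{proof}

\subsection{Two metastable states}

\begin{theorem}\label{THM: LOWER}
Let $T_L\ne T_R$. There is $\Lambda$ such that, for every large $N$, some $\Lambda$-admissible chain of length $N$ has
\[
 \tau\ge\exp(e^{N/100}).
\]
All its potentials are uniformly convex, and all but one are quadratic.
\end{theorem}

\begin{proof}
We start the chain constructed above from $0$, and from the point $x_*$ with $\zeta_0=2\sqrt{I_*}$, $\zeta_1=\zeta_2=0$, $y=0$. Note that $|x_*|^2\le CI_*$. Let $t=e^\rho$.

We first show that both trajectories stay in $\cU$. In Duhamel's formula, the anharmonic force contributes at most $C\eps I_*^2/\gamma_a\le1$ to $|\zeta_a|$ for $a=1,2$. By Lemma~\ref{LEM: FAST} it contributes at most $C\eps I_*^2e^{8n}\le1$ to $|y|$. So these three quantities are at most $1+C|Z_s|$ at every time $s$. On $[k,k+1]$ we have $\sup|Z_s|\le C|Z_k|+C\sup|B_s-B_k|$. By the covariance bound in Lemma~\ref{LEM: FAST}, the probability of leaving $\cU$ before time $t$ is at most $CNt\,e^{-c\rho^2/N}$, which tends to $0$.

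Let $\delta=\rho^{-4}$, so that $\delta I_*=\rho^4$. Lemma~\ref{LEM: DRIFT} gives, on $\cD$,
\begin{equation}\label{EQ: EXP}
 Le^{\pm\delta\Psi}=\delta\gamma_0e^{\pm\delta\Psi}\Big(\pm2I\Big(\frac{I^2}{I_*^2}-1\Big)+O(I_*^{3/4})\Big).
\end{equation}

Start from $0$, and stop at time $t$, on leaving $\cU$, or when $I$ reaches $I_*/2$, whichever comes first. By~\eqref{EQ: EXP}, $Le^{\delta\Psi}$ is negative for $I_*/4\le I\le I_*/2$, and at most $e^{\delta I_*/4}$ for $I\le I_*/4$. By Dynkin's formula, the process stops at $I=I_*/2$ with probability at most $Ct\,e^{-\rho^4/4}$.

Start from $x_*$, and stop at time $t$, on leaving $\cU$, or when $I$ reaches $2I_*$. Let $f=\psi(I/I_*)e^{-\delta\Psi}$, where $\psi\ge0$ is a fixed smooth function equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Then $f(x_*)=0$. Within $\cU$ we have $Lf\le0$ for $2I_*\le I\le3I_*$ by~\eqref{EQ: EXP}, and $Lf=0$ for $I\ge4I_*$. For $3I_*\le I\le4I_*$, it follows from~\eqref{EQ: ZETA} and Lemma~\ref{LEM: DRIFT} that
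\[
 |Lf|\le C(\gamma_0+\eps)I_*^3e^{-\delta\Psi}\le e^{-3\delta I_*}.
\]
By Dynkin's formula, the process stops at $I=2I_*$ with probability at most $Ct\,e^{-\rho^4}$.

Thus, with probability tending to one, at time $t$ the first trajectory has $I<I_*/2$ and the second has $I>2I_*$. Hence $\|P_t(0,\cdot)-P_t(x_*,\cdot)\|_{\TV}\ge1/2$. Comparison with~\eqref{EQ: TAU} gives $\tau\ge e^\rho/\log(CI_*)$. Since $\rho\ge e^{(N-4)/80}$, the theorem follows.
\end{proof}

Hypocoercive estimates in the sense of~\cite{Vil} take a Poincar\'e inequality for the steady state as an input. Combining Theorem~\ref{THM: LOWER} with the second bound in~\eqref{EQ: UPPER} shows how weak this input can be.

\begin{corollary}
For large $N$, the steady state of the chain in Theorem~\ref{THM: LOWER} has $C_P(\mu)\ge\exp(e^{N/200})$. At equal temperatures, the same potentials give $C_P(\mu)\le C$, by uniform convexity.
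\end{corollary}

\begin{remark}
For $T_L=T_R$, take the harmonic chain of Lemma~\ref{LEM: MODES}, with $\eps=0$. By~\eqref{EQ: ZETA}, $\zeta_0(X_t)$ has mean $e^{\lambda_0t}\zeta_0(x)$ and variance at most $s_0\le C$. By Chebyshev's inequality, the laws at time $1/\gamma_0$ of the processes started from $0$ and from a suitable $x$ with $|x|\le C$ are at distance at least $1/2$. So $\tau\ge c/\gamma_0\ge e^N$ for large $N$. This recovers the effect found in~\cite{BM} and completes the proof of~\eqref{EQ: MAIN}.
\end{remark}

\section{Conclusion}
For anharmonic chains with bounded second and third derivatives, we have shown that 1) the worst relaxation time is singly exponential in $N^{1+o(1)}$ at equal temperatures, and 2) it is doubly exponential in $N^{1+o(1)}$ at any two different temperatures. The upper bounds apply in particular to homogeneous chains with an anharmonicity of fixed size, although we do not expect them to be sharp there. Our results do not cover superquadratic potentials, and they do not decide whether the factor $\log N$ in~\eqref{EQ: MAIN} can be removed.

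\end{document}
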